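\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bfU}{\mathbf U}
\newcommand{\dU}{\dot{\mathbf U}}
\newcommand{\bfB}{\mathbf B}
\newcommand{\dB}{\dot{\mathbf B}}
\newcommand{\bfA}{\mathbf A}
\newcommand{\bfL}{\mathbf L}
\newcommand{\bfi}{\mathbf i}
\newcommand{\bfw}{\mathbf w}
\newcommand{\bfz}{\mathbf z}
\newcommand{\bfb}{\mathbf b}
\newcommand{\bfe}{\mathbf e}
\newcommand{\Oq}{\mathcal O_q}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\sS}{\mathscr S}
\newcommand{\K}{\mathbb K}
\newcommand{\mbz}{\mathbb Z}
\newcommand{\mbn}{\mathbb N}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sft}{\mathsf t}
\newcommand{\sfn}{\mathsf n}
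\newcommand{\ti}{\widetilde}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\dt}{\delta}
\newcommand{\Dt}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varpi}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sg}{\Sigma}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title{The dual canonical basis of quantum double Bruhat cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected symmetrizable Kac--Moody group and let $\Oq(G^{u,v})$ be the quantized coordinate ring of a double Bruhat cell. Cluster monomials are known to be dual canonical for quantum unipotent cells. We compare the comultiplication of the modified quantum group with that of half of a quantum group of twice the rank, and prove that $\Oq(G^{u,v})$ is isomorphic to a quantum unipotent cell, compatibly with dual canonical bases. We deduce that the Berenstein--Zelevinsky seeds make $\Oq(G^{u,v})$ a quantum cluster algebra whose cluster monomials all lie in the dual canonical basis. In particular, the conjecture of Fomin and Zelevinsky on cluster monomials holds for the coordinate ring of every simply connected simple algebraic group.
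\end{abstract}
\sloppy\maketitle

\section{Introduction}
In \cite{FZ}, Fomin and Zelevinsky conjectured that the coordinate rings of a simply connected semisimple group $G$, of $G/N$ and of related varieties are cluster algebras whose cluster monomials belong to the dual canonical basis. For quantum unipotent subgroups and cells, the cluster structure was constructed by Geiss--Leclerc--Schr\"oer \cite{GLS} and Goodearl--Yakimov \cite{GY2}. The statement on cluster monomials was proved for these algebras by Kang--Kashiwara--Kim--Oh \cite{KKKO} in symmetric type, and by Qin \cite{Q1} and McNamara \cite{Mc} in general.

Let $\dU$ be the modified quantum group and let $\dB$ be its canonical basis (see Lusztig \cite{Lu}). The basis relevant to $G$ itself is the dual of $\dB$, which is Kashiwara's global basis of $\Oq(G)$ (see \cite{K1,K3}). The relevant cluster structure comes from the double Bruhat cells $G^{u,v}$ (see \cite{BFZ}). Berenstein and Zelevinsky \cite{BZ} attached a quantum seed to each double reduced word and conjectured that its upper cluster algebra is $\Oq(G^{u,v})$. In finite type this was proved by Goodearl--Yakimov \cite{GY1} and Qin--Yakimov \cite{QY}. The algebra $\Oq(G)$ and its integral form are treated in \cite{QY,OQY}. Qin \cite{Q2} constructed analogues of the dual canonical basis for such cluster algebras by cluster-theoretic means (see also \cite{FL} for global bases of quantum cluster algebras). As far as we know, the conjecture for the dual of $\dB$ has remained open outside special cases, such as finite type $A$ and the cells with $u=1$ or $v=1$.

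In \cite{Fu}, building on \cite{FS}, Fu identified the comultiplication constants of modified quantum affine $\mathfrak{sl}_n$, up to powers of the parameter, with comultiplication constants of half of a larger quantum group. His method has two steps: multiply by an invertible element which permutes the canonical basis, and enlarge the Dynkin diagram. Fang and He \cite{FH} obtained such an identification in all symmetric types, using a framed Cartan matrix which goes back to \cite{Li,BH}. Both papers aim at positivity. Enlarged diagrams have also been used by Bi \cite{Bi} to construct cluster structures on bosonic extensions.

In this paper we apply Fu's idea to the conjecture of Fomin and Zelevinsky, for every symmetrizable Cartan matrix. After dualizing, a comparison of comultiplications becomes a map which is multiplicative up to powers of $q$ and respects dual canonical bases. We construct such a map in \ref{phi}. The Cartan matrix is enlarged as in \cite{FH}, and frozen quantum minors serve as the invertible elements. We prove in \ref{iso} that this map identifies $\Oq(G^{u,v})$ and its dual canonical basis with a quantum unipotent cell and its dual canonical basis. We then match the two cluster structures. Together with the known results on unipotent cells, this shows in \ref{main} that the Berenstein--Zelevinsky conjecture holds over $\mbz[q^{\pm1/2}]$ in all symmetrizable types, and that all cluster monomials of $\Oq(G^{u,v})$ are dual canonical. The case of a simple algebraic group is \ref{group}.

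{\bf Notation:} Let $I=\{1,\dots,r\}$ and let $(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix with $d_ia_{ij}=d_ja_{ji}$ for positive integers $d_i$. Let $W$ be the Weyl group. Let $P$ be a weight lattice, with linearly independent simple roots $\al_i$, fundamental weights $\vp_i$ and a $W$-invariant rational form such that $(\al_i,\al_j)=d_ia_{ij}$ and $(\al_i,\vp_j)=d_i\dt_{i,j}$. Put $\langle i,\la\rangle=(\al_i,\la)/d_i$. Let $P^+$ be the set of dominant weights, $Q=\sum\mbz\al_i$ and $Q^+=\sum\mbn\al_i$. Let $P_0$ be the group of $W$-invariant weights. We identify $\bar P=P/P_0$ with $\bigoplus\mbz\vp_i$.

Let $\sZ=\mbz[q^{\pm1/2}]$, $\K=\mathbb Q(q^{1/2})$ and $q_i=q^{d_i}$. Let $\K_0\subset\K$ be the local ring at $q^{1/2}=0$. The word \emph{antilinear} refers to $q^{1/2}\mapsto q^{-1/2}$. We write $f\doteq g$ if $f=q^{k/2}g$ for some $k\in\mbz$. A linear map between spaces with given bases is called \emph{based} if it sends each basis element to a basis element or to $0$, and no two basis elements have the same nonzero image.

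\section{Preliminaries}
Let $\bfU=\bfU^-\bfU^0\bfU^+=\bigoplus_{\bt\in Q}\bfU_\bt$ be the quantum group over $\K$ with generators $E_i,F_i,K_i^{\pm1}$. Modules are $P$-graded, and $K_i$ acts in weight $\zeta$ by $q^{(\al_i,\zeta)}$. We use the comultiplication
$$\Dt(E_i)=E_i\ot K_i^{-1}+1\ot E_i,\quad \Dt(F_i)=F_i\ot1+K_i\ot F_i,\quad\Dt(K_i)=K_i\ot K_i.$$
Results of \cite{Lu} are translated by inverting the parameter and reversing tensor factors. We have
\begin{equation}\label{divided}
\Dt(F_i^{(n)})=\sum_{s+t=n}q_i^{-st}F_i^{(s)}K_i^t\ot F_i^{(t)}.
\end{equation}
Let $a\mapsto\bar a$ be the bar involution. Let $T$ be the anti-automorphism which interchanges $E_i,F_i$ and fixes $K_i$. For a reduced expression $y=s_{i_1}\cdots s_{i_n}$ put
$$\bfU_y^-=\K[F_{i_1}]\cdots\K[F_{i_n}],\qquad \bfU_y^+=\K[E_{i_1}]\cdots\K[E_{i_n}].$$
These spaces depend only on $y$ (see \cite{K2}), and $T(\bfU_y^-)=\bfU_{y^{-1}}^+$.

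For $\la\in P^+$ let $V(\la)$ and $V(-\la)$ be the simple integrable modules of highest weight $\la$ and lowest weight $-\la$. Their extremal canonical basis vectors are denoted by $\eta_{y\la}$ and $\xi_{-y\la}$. Each of these modules has a nondegenerate symmetric form with $(am,m')=(m,T(a)m')$, for which the extremal vectors have norm $1$.

Let $F_i^{\max}m$ denote the last nonzero vector $F_i^{(n)}m$. If $m,m'$ are weight vectors of integrable modules and both are killed by $E_i$, then \eqref{divided} gives
\begin{equation}\label{max}
F_i^{\max}(m\ot m')=F_i^{\max}m\ot F_i^{\max}m'.
\end{equation}
Hence $\eta_{y(\la+\mu)}=\eta_{y\la}\ot\eta_{y\mu}$ under the embedding $V(\la+\mu)\subset V(\la)\ot V(\mu)$.

A \emph{based module} is an integrable module $M$ with a basis $B$ of weight vectors satisfying three conditions: $\sZ B$ is stable under divided powers, the antilinear involution fixing $B$ is compatible with that of $\bfU$, and $B$ induces a crystal basis of $L(M)=\K_0B$. The modules $V(\pm\la)$ are based. Let $\bfB$ be the canonical basis of $\bfU^-$. The module
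$$\dU1_\zeta=\bfU\Big/\sum_i\bfU(K_i-q^{(\al_i,\zeta)})$$
and its canonical basis depend only on the class of $\zeta$ in $\bar P$. Let $\dB$ be the canonical basis of $\dU=\bigoplus_{\zeta\in\bar P}\dU1_\zeta$. The following facts are due to Kashiwara and Lusztig.

\begin{Prop}\label{known}
Let $\la,\mu\in P^+$ and $y\in W$.

$(1)$ The maps $\bfU^-\to V(\la)$, $a\mapsto a\eta_\la$, and $\bfU^+\to V(\la)$, $a\mapsto a\eta_{y\la}$, are based. The Demazure module $V_y(\la):=\bfU^+\eta_{y\la}$ equals $\bfU^-_y\eta_\la$. The analogous statements hold for $V_y(-\la):=\bfU^-\xi_{-y\la}=\bfU_y^+\xi_{-\la}$.

$(2)$ The module $V(\la)\ot V(-\mu)$ is based. Its bar involution is $m\ot m'\mapsto\Theta(\bar m\ot\bar m')$, where $\Theta=1+\sum_{\bt>0}\Theta_\bt$ is the quasi-$R$-matrix and $\Theta_\bt\in\bfU^+_\bt\ot\bfU^-_{-\bt}$. For canonical basis vectors $b_1,b_2$ of the factors, its basis vector $b_1\diamond b_2$ is the unique bar-invariant element of $b_1\ot b_2+\sum q\mbz[q]\,b_1'\ot b_2'$.

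$(3)$ The map $\pi_{\la,\mu}:\dU1_{\la-\mu}\to V(\la)\ot V(-\mu)$, $a\mapsto a(\eta_\la\ot\xi_{-\mu})$, is surjective and based. Its kernel is the submodule generated by the elements $F_i^{\langle i,\la\rangle+1}$ and $E_i^{\langle i,\mu\rangle+1}$. A given element of $\dB\cap\dU1_\zeta$ has nonzero image when $\la-\mu=\zeta$ and $\la,\mu$ are sufficiently dominant.

$(4)$ We have $T(\dB)=\dB$.
\end{Prop}

For (1) see \cite[14.4.11]{Lu}, \cite[\S3]{K2} and \cite[8.2.2]{K3}. For (2) and (3) see \cite[23.3, 24.3, 25.2]{Lu}. For (4), write $T$ as the composite of the anti-automorphism $*$ and the Chevalley involution. The first preserves $\dB$ by \cite[4.3.2]{K3}. The second induces the flip $V(\la)\ot V(-\mu)\to V(\mu)\ot V(-\la)$, so it preserves $\dB$ by (2) and (3).

The dual space $\bfU^*$ is an algebra under $fg=(f\ot g)\circ\Dt$. We say that $f\in\bfU^*$ has \emph{degree} $(\bt,\zeta)\in Q\times\bar P$ if it is supported on $\bfU_\bt$ and factors through $\dU1_\zeta$. Degrees add under multiplication. Let $\dB^*=\{b^*\mid b\in\dB\}\subset\bfU^*$ be the set of coordinate forms of $\dB$.

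For $m,m'\in V(\pm\la)$ put $\sfc_{m,m'}(a)=(m,am')$. The algebra $\Oq(G)$ is the span of the $\sfc_{m,m'}$ with $m,m'\in V(\la)$ and $\la\in P^+$. The \emph{quantum minors} are $\Dt_{y\la,y'\la}=\sfc_{\eta_{y\la},\eta_{y'\la}}$. For fixed $y,y'$ they are multiplicative in $\la$, and they equal $1$ for $\la\in P_0$.

For $f$ of degree $(\bt,\zeta)$ put $\sfn(f)=(\bt,\zeta)+(\bt,\bt)/2\in\mbz$ and $\bar f(a)=\overline{f(\bar a)}$. Define
$$\psi(f)=q^{-\sfn(f)}\bar f,\qquad\sft(f)=q^{\sfn(f)}f\circ T.$$
Let $\Dt'=(T\ot T)\Dt T$. On generators one checks that $\Dt'$ is the conjugate of $\Dt$ by the operator $m\ot m'\mapsto q^{(\wt m,\wt m')}m\ot m'$, and that the bar conjugate of $\Dt$ is the opposite of $\Dt'$. Thus
$$(f\ot g)\circ\Dt'=q^{\sfn(fg)-\sfn(f)-\sfn(g)}fg.$$
It follows that, on the span of the homogeneous forms, $\psi$ is an antilinear anti-involution and $\sft$ is an algebra involution commuting with $\psi$. Since $\sfn$ vanishes on minors, $\psi$ fixes each minor and $\sft$ interchanges its two indices. The product in \cite{BZ} is defined by $\Dt'$. The rescaling $f\mapsto q^{-\sfn(f)}f$ identifies it with ours and fixes the minors.

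For $u,v\in W$ the space $\bfU_{u,v}=\bfU_u^-\bfU^0\bfU_v^+$ is a subcoalgebra of $\bfU$. Following \cite[\S9]{BZ}, let $\Oq(G^{u,v})$ be the image of $\Oq(G)$ in $\bfU_{u,v}^*$, localized at the minors $\Dt_{u\ka,\ka}$ and $\Dt_{\ka,v^{-1}\ka}$ for $\ka\in P^+$. When the Cartan matrix is singular, using the full Cartan subalgebra would only adjoin the central Laurent polynomial ring $\K[P_0]$.

We recall quantum seeds from \cite{BZ} in the graded form that we use. Let $R$ be a graded Ore domain over $\K$ with an antilinear anti-involution $\psi$. Let $X_1,\dots,X_n$ be homogeneous $\psi$-invariant elements which commute up to powers of $q$ and whose ordered monomials are linearly independent. A \emph{Laurent monomial} is an element of the group generated by $q^{1/2}$ and the $X_j$. For $\mathbf a\in\mbz^n$ let $X^{\mathbf a}$ be the $\psi$-invariant Laurent monomial with exponent $\mathbf a$.

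A \emph{seed} $\Sg$ consists of such a family, a set of exchangeable indices, and a vector $\bfb_k\in\mbz^n$ and an integer $d(k)>0$ for each exchangeable $k$. We require that $Y_k=X^{\bfb_k}$ has degree $0$ and that
\begin{equation}\label{compatible}
Y_kX_j=q^{2d(k)\dt_{j,k}}X_jY_k\qquad(1\leq j\leq n).
\end{equation}
The other indices are frozen. The sign in \eqref{compatible} is a normalization, since negating the exchange matrix $(\bfb_k)$ changes no cluster variable. Mutation at $k$ gives a seed $\mu_k\Sg$ with the same integers $d(j)$, in which $X_k$ is replaced by
\begin{equation}\label{mutation}
X^{-\bfe_k+[-\bfb_k]_+}+X^{-\bfe_k+[\bfb_k]_+}=X^{-\bfe_k+[-\bfb_k]_+}(1+q^{-d(k)}Y_k).
\end{equation}
Here $\bfe_k$ is a unit vector and $[\ ]_+$ denotes the positive part.

A \emph{cluster monomial} is an element $X^{\mathbf a}$ of a seed in the mutation class, with $a_k\geq0$ for all exchangeable $k$. Thus frozen variables are inverted. The quantum cluster algebra is the $\sZ$-algebra generated by the cluster monomials. The upper quantum cluster algebra is the intersection of the tori $\sum_{\mathbf a}\sZ X^{\mathbf a}$ of all seeds in the class.

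Let $\bfA=\bigoplus_{\ga\in Q^+}\bfA_\ga$, where $\bfA_\ga=(\bfU^-_{-\ga})^*$. For $\ga=\sum n_i\al_i$ put $K_\ga=\prod K_i^{n_i}$. For $a\in\bfU^-$ write $\Dt(a)=\sum a_1K_\ga\ot a_2$ with $a_1\in\bfU^-$ and $a_2\in\bfU^-_{-\ga}$. The product in $\bfA$ is $(xx')(a)=\sum x(a_1)x'(a_2)$. This algebra is generated by the forms $x_i$ dual to $F_i$, and it has the antilinear anti-involution $\psi(x)=q^{-(\ga,\ga)/2}\bar x$ for $x\in\bfA_\ga$.

Let $\bfB^*\subset\bfA$ be the basis dual to $\bfB$. Let $D_{y\la,y'\la}$ be the restriction of $\Dt_{y\la,y'\la}$ to $\bfU^-$. For $w\in W$ the annihilator $J_w$ of $\bfU_w^-$ is an ideal of $\bfA$. Modulo $J_w$ we have
\begin{equation}\label{normal}
D_{w\la,\la}\,x=q^{-(\ga,\la+w\la)}x\,D_{w\la,\la}\qquad(x\in\bfA_\ga),
\end{equation}
and $D_{w\la,\la}D_{w\mu,\mu}\doteq D_{w(\la+\mu),\la+\mu}$ (see \cite{Ki,KO}). The \emph{quantum unipotent cell} $\bfA^w$ is the localization of $\bfA/J_w$ at the $D_{w\la,\la}$. Let $\bfL^w$ be the set of nonzero $\psi$-invariant elements of the form $q^{k/2}xD_{w\la,\la}^{-1}$ with $x\in\bfB^*$.

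\begin{Thm}\label{unipotent}
Let $\bfw=(i_1,\dots,i_n)$ be a reduced word for $w$ and put $w_k=s_{i_1}\cdots s_{i_k}$.

$(1)$ The quantum unipotent subgroup $\bfA(w)\subset\bfA$ is a graded Ore domain. It contains the restrictions of the forms $\sfc_{\eta_{w\la},m}$ for $m\in V(\la)$, and $\bfA(w)\cap J_w=0$. Its localization at the $D_{w\la,\la}$ is $\bfA^w$, and $\bfL^w$ is a basis of $\bfA^w$.

$(2)$ There is a seed $\Sg(\bfw)$ with $X_k\doteq D_{w_k\vp_{i_k},\vp_{i_k}}$ and $d(k)=d_{i_k}$, in which $k$ is exchangeable if and only if $i_k$ occurs again later in $\bfw$. All cluster variables lie in $\bfA(w)$. The mutation class contains a seed $\Sg'(\bfw)$ whose exchangeable variables are, up to powers of $q^{1/2}$, the minors $D_{w\vp_{i_k},w_k\vp_{i_k}}$ for these same $k$, with associated integers $d_{i_k}$.

$(3)$ The quantum cluster algebra and the upper quantum cluster algebra of $\Sg(\bfw)$ both equal $\sZ\bfL^w$. Every cluster monomial lies in $\bfL^w$.
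\end{Thm}

Part (1) is contained in \cite{Ki} and \cite{KO}; see in particular \cite[Theorem 4.13]{KO}. Part (2) and the equalities in (3) come from \cite[Theorem 7.3]{GY2}, which extends \cite{GLS}. The last assertion is the theorem of \cite{KKKO,Q1,Mc}.

\section{The connection between $\dB^*$ and $\ti\bfB^*$}
Let $\ti I=I\sqcup\{i'\mid i\in I\}$. We extend the Cartan matrix by
$$a_{ij'}=a_{j'i}=-\dt_{i,j},\qquad a_{i'j'}=2\dt_{i,j},\qquad d_{i'}=d_i.$$
Objects attached to this matrix carry a tilde. Thus $\bfU$ is a Hopf subalgebra of $\ti\bfU$, and $\bfB\subset\ti\bfB$. We choose $\ti P$ with a $W$-equivariant restriction map $\La\mapsto\La^\circ$ to $P$ which sends $\al_i,\vp_i,\al_{i'},\vp_{i'}$ to $\al_i,\vp_i,-\vp_i,0$. For $\La\in\ti P^+$ we identify $\bfU\eta_\La\subset\ti V(\La)$ with $V(\La^\circ)$.

For $\la\in\sum_{i\in I}\mbn\vp_i$ put
$$\la'=\sum_{i\in I}\langle i,\la\rangle\al_{i'},\qquad F_\la=\prod_{i\in I}F_{i'}^{(\langle i,\la\rangle)}.$$
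The element $F_\la$ commutes with $\bfU^+$ and raises $P$-weights by $\la$. Every $\ga\in\ti Q^+$ is uniquely of the form $\bt+\la'$ with $\bt\in Q^+$. The components of $\ti\bfA$ with $\la=0$ form the subalgebra $\bfA$.

The next lemma passes from $\bfU^+$ to $\dU$. Its proof is modelled on \cite[\S8.2]{K3} (see also \cite[\S2]{BW}).

\begin{Lem}\label{extend}
Let $(M,B)$ be a based module and let $m\in M$ have weight $\zeta$. If $a\mapsto am$ is a based map $\bfU^+\to M$, then it is also a based map $\dU1_\zeta\to M$.
\end{Lem}
\begin{proof}
By \ref{known}(3) and integrability, the map factors through a homomorphism $h:N=V(\la)\ot V(-\mu)\to M$ for suitable $\la,\mu$. It suffices to show that $h$ is based. Since $h(\eta_\la\ot a\xi_{-\mu})=am$ for $a\in\bfU^+$, the restriction of $h$ to $\eta_\la\ot V(-\mu)$ is based.

Write $L(\pm\la)$ for $L(V(\pm\la))$. Let $L'$ be the smallest $\K_0$-submodule of $L(N)$ which contains $\eta_\la\ot L(-\mu)$ and is stable under the Kashiwara operators $\tilde f_i$. We show that $L(\la)_{\la-\bt}\ot L(-\mu)\subset L'$ by induction on the height of $\bt$. If $\bt\neq0$, then $L(\la)_{\la-\bt}$ is spanned by vectors $F_i^{(k)}m_0$, where $k\geq1$ and $m_0\in L(\la)$ is a weight vector killed by $E_i$. By induction $m_0\ot L(-\mu)\subset L'$. Decomposing $L(-\mu)$ into $i$-strings, we are reduced to the claim for a tensor product of two finite-dimensional simple modules in rank one. There it follows from Nakayama's lemma, since the first factor of a highest element of a tensor product of crystals is highest.

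Thus $L'=L(N)$, and so $h(L(N))\subset L(M)$. Let $h_0$ be the induced map modulo $q^{1/2}$. It commutes with the Kashiwara operators. For a crystal element $c=b_1\ot b_2$, the first factor of $\tilde e_i^{\ep_i(c)}c$ is $\tilde e_i^{\ep_i(b_1)}b_1$. Hence $c$ is obtained from some $\eta_\la\ot b$ by applying operators $\tilde f_i$, and $h_0(c)\in B\cup\{0\}$.

If $h_0(c)\neq0$, then $\ep_i(h_0(c))=\ep_i(c)$, because $c=\tilde f_i^k\tilde e_i^kc$ for $k\leq\ep_i(c)$. Suppose that $h_0(c)=h_0(c')\neq0$. We may then apply the same operators $\tilde e_i^{\ep_i}$ to $c$ and $c'$ until both first factors are $\eta_\la$. The resulting elements have the same nonzero image, so they coincide. Therefore $c=c'$.

Finally, $h(b_1\diamond b_2)=bm$ for some $b\in\dB$, and $m\in B\cup\{0\}$. So the coefficients of this vector in $B$ are bar-invariant elements of $\sZ\cap\K_0$, that is, integers. Hence it is the element of $B\cup\{0\}$ given by $h_0(b_1\ot b_2)$.
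\end{proof}

From now on we fix $u,v\in W$ and put $z=v^{-1}$. Let $x\in\ti\bfA_{\bt+\la'}$. We call $\La\in\ti P^+$ \emph{admissible} for $x$ if there is a linear form $x_\La$ on $\ti V(\La)$ with $x(a)=x_\La(a\eta_\La)$ for all $a\in\ti\bfU^-$. Every sufficiently dominant weight is admissible. Define
$$\phi_\La(x)(a)=x_\La(aF_\la\eta_{z\La})\qquad(a\in\bfU).$$
The module $\bfU F_\la\eta_{z\La}$ is integrable and its weights are bounded above. By complete reducibility, $\phi_\La(x)\in\Oq(G)$. Note that $\phi_\La(1)=\Dt_{\La^\circ,z\La^\circ}$.

The following theorem is our version, in dual form, of the comparison of comultiplications in \cite{Fu,FH}.

\begin{Thm}\label{phi}
$(1)$ If $x\in\ti\bfB^*$ and $\La$ is admissible for $x$, then $\phi_\La(x)\in\dB^*\cup\{0\}$.

$(2)$ For $k=1,2$ let $\La_k$ be admissible for an element $x^{(k)}$ of degree $\ga_k=\bt_k+\la_k'$. Then $\La_1+\La_2$ is admissible for $x^{(1)}x^{(2)}$, and
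$$\phi_{\La_1+\La_2}(x^{(1)}x^{(2)})=q^{(\la_2',z\La_1)-(\ga_2,\La_1)-(\la_1',\la_2')/2}\,\phi_{\La_1}(x^{(1)})\,\phi_{\La_2}(x^{(2)}).$$
\end{Thm}
\begin{proof}
Suppose that the degree of $b\in\ti\bfB$ does not involve $\al_{i'}$. By \cite[14.3.2]{Lu}, $F_{i'}^{(n)}b$ is congruent to an element of $\ti\bfB$ modulo $F_{i'}^{n+1}\ti\bfU^-$. The latter space is zero in this degree. Hence $F_\la\bfB\subset\ti\bfB$, and $F_\la:V(\La^\circ)\to\ti V(\La)$ is based. By \ref{known}(1), the map
$$\bfU^+\to\ti V(\La),\qquad a\mapsto aF_\la\eta_{z\La}=F_\la a\eta_{z\La}$$
is based. By \ref{extend}, so is its extension to $\dU1_{\la+z\La^\circ}$. Since $x_\La$ is a coordinate form for the canonical basis of $\ti V(\La)$, we obtain (1).

By the definition of the product in $\ti\bfA$, for $a\in\ti\bfU^-$ we have
$$(x^{(1)}_{\La_1}\ot x^{(2)}_{\La_2})(a(\eta_{\La_1}\ot\eta_{\La_2}))=q^{(\ga_2,\La_1)}(x^{(1)}x^{(2)})(a).$$
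So $(x^{(1)}x^{(2)})_{\La_1+\La_2}$ exists and is the restriction of $q^{-(\ga_2,\La_1)}x^{(1)}_{\La_1}\ot x^{(2)}_{\La_2}$. Expand $F_{\la_1+\la_2}(\eta_{z\La_1}\ot\eta_{z\La_2})$ by \eqref{divided}. The action of $\bfU$ does not change the multiplicity of any $\al_{i'}$ in the weight of either factor. Thus the only term which contributes is
$$q^{(\la_2',z\La_1)-(\la_1',\la_2')/2}F_{\la_1}\eta_{z\La_1}\ot F_{\la_2}\eta_{z\La_2}.$$
This gives (2).
\end{proof}

\section{The connection between $\Oq(G^{u,v})$ and $\ti\bfA^w$}
We first construct the dual canonical basis of the cell. Let $\sC^{u,v}\subset\bfU_{u,v}^*$ be the algebra of restrictions of matrix coefficients of all integrable modules. It contains the images of $\Oq(G)$ and $\dB^*$. We use the same symbol for a form and its restriction.

\begin{Lem}\label{basis}
The image of $\bfU_{u,v}$ under $\pi_{\la,\mu}$ is $N_{\la,\mu}:=V_u(\la)\ot V_v(-\mu)$, and it is spanned by the vectors $b_1\diamond b_2$ which it contains. We have $\sC^{u,v}=\sum_{\la,\mu}N_{\la,\mu}^*$. The elements of $\dB^*$ with nonzero restriction give a basis $\bfB^{u,v}$ of $\sC^{u,v}$.
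\end{Lem}
\begin{proof}
We have $\bfU_v^+(\eta_\la\ot\xi_{-\mu})=\eta_\la\ot V_v(-\mu)$, and $V_v(-\mu)$ is stable under $\bfU^-$. If $M_1$ is a graded subspace and $M_2$ is $F_i$-stable, then $\K[F_i](M_1\ot M_2)=(\K[F_i]M_1)\ot M_2$. So the image is $N_{\la,\mu}$.

This finite-dimensional space is stable under the bar involution and is spanned by tensors $b_1\ot b_2$. For such a tensor, the class of $b_1\diamond b_2$ modulo $N_{\la,\mu}$ is bar-invariant and has coefficients in $q\mbz[q]$ with respect to the remaining tensors. The bar involution is unitriangular on these tensors, so this class is zero.

By \ref{known}(3), every matrix coefficient $a\mapsto p(am)$ of a weight vector $m$ in an integrable module factors through some $\pi_{\la,\mu}$. This gives $\sC^{u,v}=\sum N_{\la,\mu}^*$. If $\pi_{\la,\mu}(b)\neq0$, then $b^*$ factors through $\pi_{\la,\mu}$, and the nonzero restrictions of these $b^*$ form the dual basis of $N_{\la,\mu}^*$. Any finite subset of $\dB\cap\dU1_\zeta$ survives under one $\pi_{\la,\mu}$. Forms with different $\zeta\in\bar P$ remain independent after restriction, since $\bfU_{u,v}\bfU^0=\bfU_{u,v}$. This proves the last assertion.
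\end{proof}

In particular $\sC^{u,v}$ is graded by $Q\times\bar P$ and inherits $\psi$. Since $T(\bfU_{u,v})=\bfU_{z,u^{-1}}$, it follows from \ref{known}(4) that $\sft$ induces an isomorphism $\sC^{z,u^{-1}}\to\sC^{u,v}$ which matches the bases up to powers of $q$.

\begin{Lem}\label{frozen}
Let $\ka\in P^+$ and let $g$ be $\Dt_{u\ka,\ka}$ or $\Dt_{\ka,z\ka}$.

$(1)$ For homogeneous $f\in\sC^{u,v}$ we have $gf=q^kfg$, where the integer $k$ is a linear function of the degree of $f$.

$(2)$ Up to powers of $q$, multiplication by $g$ is an injective map $\bfB^{u,v}\to\bfB^{u,v}$.
\end{Lem}
\begin{proof}
Using $\sft$, we may assume that $g=\Dt_{u\ka,\ka}$. The form $p_0=(\eta_{u\ka},-)$ vanishes on $E_iV_u(\ka)$ for all $i$.

Let $f(a)=p(am)$, where $m$ has weight $\zeta$ in an integrable module $M$ and $p$ is supported in weight $\zeta+\bt$. After adjoining a root of $q$, we have the homomorphism
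$$M\ot V(\ka)\to V(\ka)\ot M,\qquad m_1\ot m_2\mapsto q^{(\wt m_1,\wt m_2)}\Theta(m_2\ot m_1)$$
of \cite[32.1.5]{Lu}. It sends $m\ot\eta_\ka$ to $q^{(\ka,\zeta)}\eta_\ka\ot m$. For $a\in\bfU_{u,v}$ we have $a(m\ot\eta_\ka)\in M\ot V_u(\ka)$. When $p_0\ot p$ is applied to the image of this vector, only the constant term of $\Theta$ contributes. Thus $q^{(\ka,\zeta)}gf=q^{(u\ka,\zeta+\bt)}fg$, which proves (1).

Let $\tau:V_u(\ka+\la)\to V_u(\la)$ be the restriction of $p_0\ot1$. It is $\bfU^+$-linear and sends $\eta_{u(\ka+\la)}$ to $\eta_{u\la}$. By \ref{known}(1) it is surjective and based. Hence $\tau\ot1:N_{\ka+\la,\mu}\to N_{\la,\mu}$ commutes with $\Theta$ and with the bar involutions. By \ref{known}(2) it is based. Its transpose is left multiplication by $g$, and (2) follows.
\end{proof}

By \ref{frozen} these minors are normal and are not zero divisors. Let $R^{u,v}$ be the localization of $\sC^{u,v}$ at them. It contains $\Oq(G^{u,v})$. Let $\sD\subset R^{u,v}$ be the group generated by these minors and $q^{1/2}$, and put
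$$\bfL^{u,v}=\{f\in\bfB^{u,v}\sD\mid\psi(f)=f\}.$$
Each element of $\bfB^{u,v}\sD$ has exactly one multiple by a power of $q^{1/2}$ in $\bfL^{u,v}$. Clearing denominators and using \ref{frozen}(2), we see that $\bfL^{u,v}$ is a basis of $R^{u,v}$. We call it the \emph{dual canonical basis}. It contains $q^{-\sfn(f)/2}f$ for every $f\in\bfB^{u,v}$.

Put
$$c=s_{1'}\cdots s_{r'},\qquad w=ucz\in\ti W.$$
For any $y_1,y_2\in W$ we have
\begin{equation}\label{length}
\ell(y_1cy_2)=\ell(y_1)+r+\ell(y_2).
\end{equation}
Indeed, if $\bt=\sum_{i\in I}n_i\al_i$ is a positive root, then $c\bt=\bt+\sum n_i\al_{i'}$. So each of the roots $y_1\al_{i'}$ and $y_1c\bt$ has a positive coefficient at a new simple root, and is positive. Hence the concatenated word is reduced.

For $x\in\ti\bfA_{\bt+\la'}$ and admissible $\La$, define
$$\Phi(x)=q^{(\la',\la')/4}\,\phi_\La(x)\,\phi_\La(1)^{-1}\in\Oq(G^{u,v}).$$
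By \ref{phi}(2) with $x^{(2)}=1$, this does not depend on $\La$. It has degree $(-\bt,\la)$, so $\Phi$ respects the gradings through an isomorphism $\ti Q\cong Q\times\bar P$.

\begin{Lem}\label{hom}
The map $\Phi:\ti\bfA\to R^{u,v}$ is an algebra homomorphism which commutes with $\psi$. Its kernel is $\ti J_w$.
\end{Lem}
\begin{proof}
Use the notation of \ref{phi}(2) and put $e=(\la_2',z\La_1)-(\ga_2,\La_1)$. Applying that formula to $1\cdot x^{(2)}=x^{(2)}\cdot1$ gives
$$\phi_{\La_1}(1)^{-1}\phi_{\La_2}(x^{(2)})=q^e\phi_{\La_2}(x^{(2)})\phi_{\La_1}(1)^{-1}.$$
Applying it once more, we get
$$\Phi(x^{(1)})\Phi(x^{(2)})=q^{\frac14(\la_1'+\la_2',\la_1'+\la_2')}\phi_{\La_1+\La_2}(x^{(1)}x^{(2)})\phi_{\La_1+\La_2}(1)^{-1}=\Phi(x^{(1)}x^{(2)}).$$
The algebra $\ti\bfA$ is generated by the $\psi$-invariant elements $q_i^{-1/2}x_{i'}$ and $q_i^{-1/2}x_i$. Their images are $\Dt_{\vp_i,\vp_i}$ and $q_i^{-1/2}\Dt_{s_i\vp_i,z\vp_i}\Dt_{\vp_i,z\vp_i}^{-1}$. Both are $\psi$-invariant; for the second, use the first displayed formula with $e=-d_i$. So $\Phi\psi=\psi\Phi$.

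We claim that $\bfU_v^+\eta_{z\nu}=V_z(\nu)$ for $\nu\in P^+$. If $m\in V(\nu)$ is orthogonal to the left side, then the restriction of $\sfc_{\eta_{z\nu},m}$ to $\bfU^-$ lies in $J_z$. It is zero by \ref{unipotent}(1), so $m$ is orthogonal to $\bfU^+\eta_{z\nu}$. The claim follows. Consequently
$$\bfU_{u,v}F_\la\eta_{z\La}=\bfU_u^-F_\la\bfU_z^-\eta_\La.$$
By \eqref{length} we have $\ti\bfU_w^-=\bigoplus_\la\bfU_u^-F_\la\bfU_z^-$. Hence a homogeneous element is killed by $\Phi$ exactly when it vanishes on $\ti\bfU_w^-$.
\end{proof}

The same construction for the pair $(z,u^{-1})$ gives $\Phi':\ti\bfA\to R^{z,u^{-1}}$ with kernel $\ti J_{zcu}$. Let
$$\Gamma=\sft\circ\Phi'|_{\bfA}:\bfA\to R^{u,v}.$$
This homomorphism commutes with $\psi$ and sends degree $\bt$ to degree $(\bt,-\bt)$. Its kernel is contained in $J_z$, so it is injective on $\bfA(z)$. If $m\in V(\mu)$ is a weight vector and $x(a)=(m,a\eta_\mu)$ for $a\in\bfU^-$, then by definition
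\begin{equation}\label{two maps}
\Phi(x)=\sfc_{m,\eta_{z\mu}}\Dt_{\mu,z\mu}^{-1},\qquad\Gamma(x)\doteq\sfc_{\eta_{u\mu},m}\Dt_{u\mu,\mu}^{-1}.
\end{equation}

\begin{Lem}\label{minors}
Let $y\in W$ and $\La\in\ti P^+$. Put $\nu=\La^\circ$ and $\mu=(cy\La)^\circ$. Then $\mu\in P^+$ and
$$\Phi(D_{ucy\La,\La})\doteq\Gamma(D_{z\nu,y\nu})\,\Dt_{u\mu,\mu}\,\Dt_{\nu,z\nu}^{-1}.$$
In particular, the elements $\Phi(D_{w\La,\La})$ and $q^{1/2}$ generate the group $\sD$.
\end{Lem}
\begin{proof}
Define $\la$ by $\langle i,\la\rangle=\langle i',y\La\rangle\geq0$. Then $\eta_{cy\La}=F_\la\eta_{y\La}$ and $T(F_\la)\eta_{cy\La}=\eta_{y\La}$. By \eqref{length} we have $\ell(s_icy)>\ell(cy)$ for $i\in I$, so $E_i\eta_{cy\La}=0$. Thus $\mu\in P^+$. We identify $\bfU\eta_{cy\La}$ isometrically with $V(\mu)$, so that $\eta_{ucy\La}=\eta_{u\mu}$.

Let $m\in V(\mu)$ be the orthogonal projection of $F_\la\eta_{z\La}$. The degree of $D_{ucy\La,\La}$ lies in $Q^++\la'$, and therefore $\phi_\La(D_{ucy\La,\La})=\sfc_{\eta_{u\mu},m}$. For $a\in\bfU^-$ the element $T(a)$ commutes with $F_\la$, and so
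$$(m,a\eta_\mu)=(F_\la T(a)\eta_{z\La},\eta_{cy\La})=(T(a)\eta_{z\La},\eta_{y\La})=D_{z\nu,y\nu}(a).$$
The formula now follows from \eqref{two maps}.

For $y=z$ it reads $\Phi(D_{w\La,\La})\doteq\Dt_{u\mu,\mu}\Dt_{\nu,z\nu}^{-1}$. If $\La=\vp_{i'}$, then $\mu=\vp_i$ and $\nu=0$. If $\La=\vp_i$, then $\nu=\vp_i$. This gives the last assertion.
\end{proof}

To prove surjectivity we must also reach the lowest weight modules. For this we use a homomorphism of Parthasarathy--Ranga Rao--Varadarajan type.

\begin{Lem}\label{lowest}
Let $\mu\in P^+$ and let $m\in V(-\mu)$ be a weight vector. There exist $\ka,\nu\in P^+$ and $m'\in V(\nu)$ such that $\Dt_{\ka,z\ka}\,\sfc_{m,\xi_{-\mu}}=\sfc_{m',\eta_{z\nu}}$ in $\sC^{u,v}$.
\end{Lem}
\begin{proof}
Take $\nu$ sufficiently dominant. Then $\ka=\nu+v\mu$ is dominant, and there is $m_0\in V(\nu)$ of weight $\ka-\mu$ with
$$(m_0,a\eta_\nu)=(\xi_{-\mu},a\xi_{-v\mu})\qquad(a\in\bfU^-).$$
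Replacing $a$ by $F_i^na$ shows that $E_i^nm_0=0$ for $n>\langle i,\mu\rangle$. By rank one theory, $F_i^nm_0=0$ for $n>\langle i,\ka\rangle$. So by \ref{known}(3) there is a homomorphism $h:V(\ka)\ot V(-\mu)\to V(\nu)$ with $h(\eta_\ka\ot\xi_{-\mu})=m_0$.

Choose a homogeneous $e\in\bfU^+$ with $e\xi_{-\mu}=\xi_{-v\mu}$. Then $em_0$ has weight $\nu$ and $(em_0,\eta_\nu)=1$. Thus $h(\eta_\ka\ot\xi_{-v\mu})=\eta_\nu$.

The space $M=V_z(\ka)\ot V(-\mu)$ contains $\bfU_{z,u^{-1}}(\eta_\ka\ot V(-\mu))$. In particular $\eta_{z\nu}\in\bfU_z^-\eta_\nu\subset h(M)$. The weight space of $M$ of weight $z\nu=z\ka-\mu$ is spanned by $\eta_{z\ka}\ot\xi_{-\mu}$. Hence $h(\eta_{z\ka}\ot\xi_{-\mu})=t\,\eta_{z\nu}$ with $t\neq0$. For $a\in\bfU_{z,u^{-1}}$ it follows that
$$(\eta_{z\nu},a\,h(\eta_\ka\ot m))=t\,(\Dt_{z\ka,\ka}\,\sfc_{\xi_{-\mu},m})(a).$$
Applying $\sft$ gives the assertion, with $m'$ a scalar multiple of $h(\eta_\ka\ot m)$.
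\end{proof}

\begin{Thm}\label{iso}
Let $u,v\in W$ and $w=ucv^{-1}$. Then $R^{u,v}=\Oq(G^{u,v})$, and $\Phi$ induces an algebra isomorphism
$$\ti\bfA^w\xrightarrow{\ \sim\ }\Oq(G^{u,v})$$
which commutes with $\psi$ and maps $\ti\bfL^w$ bijectively onto $\bfL^{u,v}$.
\end{Thm}
\begin{proof}
By \ref{hom} and \ref{minors}, $\Phi$ induces an injective homomorphism on $\ti\bfA^w$ which commutes with $\psi$. Its image $S$ satisfies $\sD\subset S\subset\Oq(G^{u,v})$.

By \eqref{two maps}, $S$ contains all $\sfc_{m,\eta_{z\nu}}$. By \ref{lowest} it contains all $\sfc_{m,\xi_{-\mu}}$. Given $\la\in\sum_{i\in I}\mbn\vp_i$, take $\La=\sum\langle i,\la\rangle\vp_{i'}$. Then $\phi_\La(1)=1$, and $F_\la\eta_{z\La}=\eta_{c\La}$ is the highest weight vector of a copy of $V(\la)$. So $S$ contains all $\sfc_{m,\eta_\la}$. Weights in $P_0$ do not affect these forms. By \ref{basis}, the products $\sfc_{m,\eta_\la}\sfc_{m',\xi_{-\mu}}$ span $\sC^{u,v}$. Hence $S=R^{u,v}$.

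By \ref{phi}(1) and \ref{minors} we have $\Phi(\ti\bfL^w)\subset\bfL^{u,v}$. Both sets are bases, so they are equal.
\end{proof}

The proof also shows that every element of $\bfL^{u,v}$ has a numerator in $\dB^*\cap\Oq(G)$. Thus in infinite type it makes no difference whether $\bfL^{u,v}$ is defined from all of $\dB^*$ or only from its elements in $\Oq(G)$.

\section{The connection between $\bfL^{u,v}$ and cluster monomials}
We recall the seeds of \cite{BFZ,BZ}. Let $n=r+\ell(u)+\ell(v)$. A \emph{double reduced word} is a sequence $\bfi=(i_1,\dots,i_n)$ which begins with $1,\dots,r$ and continues with a shuffle of a reduced word for $u$, written in negative letters, and a reduced word for $v$. With the convention $s_j=1$ for $j<0$, put
$$\ga_k=s_{-i_1}\cdots s_{-i_k}\vp_{|i_k|},\qquad\dt_k=s_{i_n}\cdots s_{i_{k+1}}\vp_{|i_k|},\qquad X_k=\Dt_{\ga_k,\dt_k}.$$

We call $|i_k|$ the colour of $k$, and write $\ep_k$ for the sign of $i_k$. Let $k^-$ and $k^+$ be the previous and next indices of the same colour. The index $k$ is exchangeable if both exist. So the frozen variables are the $\Dt_{\vp_i,z\vp_i}$ and $\Dt_{u\vp_i,\vp_i}$. For $k>r$ let $k(j)$ be the last index $\leq k$ of colour $j$. For exchangeable $k$ of colour $i$, put $d(k)=d_i$ and
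\begin{equation}\label{column}
\begin{split}
\bfb_k={}&\ep_{k^+}\bfe_{k^+}-\ep_k\bfe_{k^-}\\
&+\frac12\sum_{j\neq i}a_{ji}\Big(\ep_{k^+}\bfe_{k^+(j)}-\ep_k\bfe_{k(j)}+\sum_{\substack{k<p<k^+\\|i_p|=j}}\ep_p(\bfe_p-\bfe_{p^-})\Big).
\end{split}
\end{equation}
Collecting terms gives the $k$th column of the exchange matrix of \cite[\S8]{BZ}. We denote these data by $\Sg^{\rm BZ}(\bfi)$. By \cite[Theorems 8.3 and 10.1]{BZ},
\begin{equation}\label{commute}
X_kX_l=q^{(\ga_k,\ga_l)-(\dt_k,\dt_l)}X_lX_k\qquad(l<k),
\end{equation}
and these exponents and the vectors $\bfb_k$ satisfy \eqref{compatible}. By the next lemma, $\Sg^{\rm BZ}(\bfi)$ is a seed in $R^{u,v}$ as soon as its ordered monomials are linearly independent. This independence will be obtained in \ref{match}.

\begin{Lem}\label{degree}
Write $\bfb_k=(b_{pk})_p$. Then $\sum_pb_{pk}\deg X_p=0$.
\end{Lem}
\begin{proof}
Let $i$ be the colour of $k$, and let $\theta=\vp_i+s_i\vp_i+\sum_{j\neq i}a_{ji}\vp_j$. Then $\theta\in P_0$. Let $p>r$. If $\ep_p=1$, then $\ga_p=\ga_{p^-}$. If $i_p=-i$, then $\ga_{p^-}+\ga_p+\sum_{j\neq i}a_{ji}\ga_{p(j)}=\theta$.

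Substitute $\ga_p$ for $\bfe_p$ in \eqref{column}. The innermost sum telescopes to $\ga_{k(j)}-\ga_{k^+(j)}$, and we obtain
$$\sum_pb_{pk}\ga_p=\Big(\ga_k+\frac{\ep_{k^+}-1}2\theta\Big)-\Big(\ga_k+\frac{\ep_k-1}2\theta\Big)=\frac{\ep_{k^+}-\ep_k}2\,\theta.$$
The $\dt_p$ satisfy the same two relations with the signs of the letters interchanged, and the same calculation gives $\sum_pb_{pk}\dt_p=\frac12(\ep_{k^+}-\ep_k)\theta$. Since $X_p$ has degree $(\ga_p-\dt_p,\dt_p)$, the lemma follows.
\end{proof}

Fix reduced words $\mathbf u$ and $\mathbf v$ for $u$ and $v$, and let $\bfz=(j_1,\dots,j_{\ell(v)})$ be the reverse of $\mathbf v$. Write $u_l$ and $z_k$ for the products of the initial segments of $\mathbf u$ and $\bfz$. By \eqref{length}, $\bfw=(\mathbf u,1',\dots,r',\bfz)$ is a reduced word for $w$.

We identify $\ti\bfA^w$ with $R^{u,v}$ by \ref{iso}. Let $\sS$ be the mutation class of $\Sg(\bfw)$. By \ref{minors}, its frozen variables and $q^{1/2}$ generate $\sD$. Let $\Sg,\Sg'$ be two seeds in $R^{u,v}$ whose frozen variables have this property. We call them \emph{similar} if their exchangeable indices can be matched so that $d'(k)=d(k)$ and $X_k'\in X_k\sD$. This is a variant of the notions in \cite{Fr,Q2}. Similar seeds have the same Laurent monomials and the same cluster monomials. No condition on exchange matrices is needed, for the following reason.

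\begin{Lem}\label{rigid}
Let $\Sg\in\sS$ and let $k$ be exchangeable.

$(1)$ The element $Y_k$ is the only $\psi$-invariant Laurent monomial of $\Sg$ which has degree $0$ and satisfies \eqref{compatible}.

$(2)$ If $\Sg'$ is similar to $\Sg$, then $Y_k'=Y_k$, and $\mu_k\Sg'$ is similar to $\mu_k\Sg$.
\end{Lem}
\begin{proof}
Let $Z$ be the ratio of two monomials as in (1). It has degree $0$ and commutes with all variables of $\Sg$. These generate the skew field of fractions, so $Z$ is central. Since $Z$ commutes with every $Y_j$, it involves no exchangeable variable. Hence $Z\doteq\prod_jD_{w\vp_j,\vp_j}^{n_j}$, where $j$ runs over the distinct letters of $\bfw$.

Put $\La=\sum n_j\vp_j$. The degree condition says that $w\La=\La$. For each such $j$ the image of $x_j$ in $\ti\bfA^w$ is nonzero. So \eqref{normal} gives $0=(\al_j,\La+w\La)=2d_jn_j$. Thus $Z\doteq1$, and $\psi$-invariance gives (1).

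In (2), $Y_k'$ commutes with $\sD$, so it satisfies the conditions of (1). Thus $Y_k'=Y_k$. It follows that $\bfb_k$ and $\bfb_k'$ have the same exchangeable entries. By \eqref{mutation}, the two new variables differ by a factor in $\sD$.
\end{proof}

We can now compare the two cluster structures. At the level of quivers, the passage from a double word to a positive word is known from Shen--Weng \cite{SW}. Here the variables themselves have to be matched under $\Phi$.

\begin{Prop}\label{match}
Let $\bfi$ be a double reduced word obtained by shuffling $-\mathbf u$ and $\mathbf v$. Then $\Sg^{\rm BZ}(\bfi)$ is a seed in $R^{u,v}$, and it is similar to a member of $\sS$.
\end{Prop}
\begin{proof}
We first treat $\bfi_0=(1,\dots,r,-\mathbf u,\mathbf v)$. Its minors of colour $j$ are the distinct terms of the sequence
\begin{equation}\label{chain}
\Dt_{\vp_j,z\vp_j},\dots,\Dt_{u_l\vp_j,z\vp_j},\dots,\Dt_{u\vp_j,z\vp_j},\dots,\Dt_{u\vp_j,z_k\vp_j},\dots,\Dt_{u\vp_j,\vp_j},
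\end{equation}
in which $l$ increases and then $k$ decreases. Let $\mathcal X$ be the set of exchangeable minors at the positions of the negative letters.

\emph{Step 1.} Let $Z=\Dt_{u_l\vp_i,z\vp_i}\in\mathcal X$ be the minor at position $r+l$. We claim that
\begin{equation}\label{linear}
\Gamma(x)Z=q^{(\bt,z\vp_i)}Z\,\Gamma(x)\qquad(x\in\bfA(z)\cap\bfA_\bt).
\end{equation}
Let $Z'=\Dt_{u\vp_j,z_k\vp_j}$, where $0\leq k\leq\ell(v)$. Then $Z'Z=q^eZZ'$ with $e=(u\vp_j,u_l\vp_i)-(z_k\vp_j,z\vp_i)$. If $Z'$ occurs after $Z$, this is \eqref{commute}. Otherwise $u\vp_j=u_l\vp_j$ and $z_k\vp_j=z\vp_j$, so $e=0$ and \eqref{commute} applies again.

By \eqref{two maps},
\begin{equation}\label{Gamma minor}
\Gamma(D_{z_k\vp_j,\vp_j})\doteq\Dt_{u\vp_j,z_k\vp_j}\Dt_{u\vp_j,\vp_j}^{-1}.
\end{equation}
So \eqref{linear} holds for the variables of $\Sg(\bfz)$. Every element of $\bfA(z)$ is a Laurent polynomial in these variables. As $\Gamma$ is injective on $\bfA(z)$, it extends to fractions, and the claim follows.

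\emph{Step 2.} Let $\Sg_0$ be a seed in the mutation class of $\Sg(\bfz)$. We say that $\Sg\in\sS$ \emph{extends} $\Sg_0$ if, up to factors in $\sD$, its list of exchangeable variables consists of the elements of $\mathcal X$ and the images under $\Gamma$ of the exchangeable variables of $\Sg_0$, with the same integers $d(k)$. We claim that $\mu_k\Sg$ then extends $\mu_k\Sg_0$, for every exchangeable index $k$ of $\Sg_0$.

By \eqref{Gamma minor}, the frozen variable of $\Sg_0$ of colour $j$ is sent into $\Dt_{u\vp_j,z\vp_j}\sD$. This minor lies in $\mathcal X$ if $j$ occurs in $\mathbf u$, and in $\sD$ otherwise. So each variable of $\Sg_0$ is sent either into $\sD$ or, modulo $\sD$, to an exchangeable variable of $\Sg$. No exchangeable variable of $\Sg$ arises twice.

Let $Y^0_k$ be the element $Y_k$ of $\Sg_0$. Then $\Gamma(Y^0_k)$ is a $\psi$-invariant Laurent monomial of $\Sg$ of degree $0$. It commutes with $\sD$ by \ref{frozen}(1), and with $\mathcal X$ by \eqref{linear}. Its commutation with the other variables is given by \eqref{compatible} for $\Sg_0$. By \ref{rigid}(1) it equals the element $Y_k$ of $\Sg$. Now compare the formulas \eqref{mutation} for the two seeds. By the preceding paragraph, their monomial factors agree modulo $\sD$ after applying $\Gamma$. This proves the claim.

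\emph{Step 3.} The seed $\Sg(\bfw)$ extends the seed $\Sg'(\bfz)$ of \ref{unipotent}(2). Indeed, by \eqref{two maps} the exchangeable positions in the subword $\mathbf u$ give $\mathcal X$ modulo $\sD$. The positions of $1',\dots,r'$ are frozen. By \ref{minors}, the exchangeable positions in the subword $\bfz$ give the elements $\Gamma(D_{z\vp_{j_k},z_k\vp_{j_k}})$ modulo $\sD$, for those $k$ such that $j_k$ occurs again later in $\bfz$.

By Step 2, some $\Sg\in\sS$ extends $\Sg(\bfz)$. By \eqref{chain} and \eqref{Gamma minor}, its exchangeable variables are those of $\Sg^{\rm BZ}(\bfi_0)$ up to factors in $\sD$. Hence the $n$ minors of $\bfi_0$ generate the group of Laurent monomials of $\Sg$ modulo powers of $q^{1/2}$. This group is free abelian of rank $\ell(w)=n$, so they form a basis of it. Therefore $\Sg^{\rm BZ}(\bfi_0)$ is a seed similar to $\Sg$.

\emph{Step 4.} Every shuffle is reached from $\bfi_0$ by moves $(i_k,i_{k+1})=(-i,j)\mapsto(j,-i)$. Suppose that the proposition holds for $\bfi$, and let $\bfi'$ be the result of such a move. If $i\neq j$, the minors are only renumbered and there is nothing to prove.

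Let $i=j$. Put $y=s_{-i_1}\cdots s_{-i_{k-1}}$ and $y'=s_{i_n}\cdots s_{i_{k+2}}$. Then $X_k=\Dt_{ys_i\vp_i,y's_i\vp_i}$ is replaced by $X_k'=\Dt_{y\vp_i,y'\vp_i}$, and the other minors are unchanged. We use the determinantal identity of \cite[Proposition 3.2]{GLS}, whose proof we recall in the present generality.

The vector $\eta_{\vp_i}\ot\eta_{s_i\vp_i}-q_i\eta_{s_i\vp_i}\ot\eta_{\vp_i}$ is a highest weight vector of weight $\chi=\vp_i+s_i\vp_i$. Since $\ell(ys_i)>\ell(y)$, induction on $\ell(y)$ using \eqref{max} gives
$$\eta_{y\chi}=\eta_{y\vp_i}\ot\eta_{ys_i\vp_i}-q_i\eta_{ys_i\vp_i}\ot\eta_{y\vp_i}$$
in the submodule that it generates. The same holds for $y'$. Thus $\Dt_{y\chi,y'\chi}(a)$ is the coefficient of $\eta_{y\vp_i}\ot\eta_{ys_i\vp_i}$ in $a\eta_{y'\chi}$. As $\chi\equiv-\sum_{l\neq i}a_{li}\vp_l$ modulo $P_0$, this says that
$$X_k'X_k=q_iX_{k^-}X_{k+1}+\prod_{l\neq i}X_{k(l)}^{-a_{li}}.$$

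By \eqref{column} we have $\bfb_k=\bfe_{k^-}+\bfe_{k+1}+\sum_{l\neq i}a_{li}\bfe_{k(l)}$. So $X_k'$ is the sum of the two monomials in \eqref{mutation}, each multiplied by a power of $q^{1/2}$. Both powers are $1$, because $X_k'$ is $\psi$-invariant. Hence the minors of $\bfi'$ are the variables of $\mu_k\Sg^{\rm BZ}(\bfi)$. By \ref{rigid}(2), the proposition holds for $\bfi'$.
\end{proof}

We come to the main result.

\begin{Thm}\label{main}
Let the Cartan matrix be symmetrizable, let $u,v\in W$, and let $\bfi$ be any double reduced word for $(u,v)$.

$(1)$ The quantum cluster algebra and the upper quantum cluster algebra of $\Sg^{\rm BZ}(\bfi)$ over $\mbz[q^{\pm1/2}]$ both equal the integral form $\sZ\bfL^{u,v}$ of $\Oq(G^{u,v})$.

$(2)$ Every cluster monomial belongs to the dual canonical basis $\bfL^{u,v}$.
\end{Thm}
\begin{proof}
Let $-\mathbf u$ and $\mathbf v$ be the two words shuffled in $\bfi$. By \ref{match} and \ref{rigid}(2), every seed in the mutation class of $\Sg^{\rm BZ}(\bfi)$ is similar to a member of $\sS$, and conversely. So the two classes have the same tori and the same cluster monomials. Both statements now follow from \ref{iso} and from \ref{unipotent}(3), applied to $w\in\ti W$.
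\end{proof}

\begin{Coro}\label{group}
Let $G$ be a simply connected simple algebraic group, let $w_0$ be the longest element of $W$, and let $\bfi$ be a double reduced word for $(w_0,w_0)$. Every cluster monomial of $\Sg^{\rm BZ}(\bfi)$ with nonnegative frozen exponents equals $q^{-\sfn(b^*)/2}b^*$ for some $b\in\dB$.
\end{Coro}
\begin{proof}
Here $\bfU_{w_0,w_0}=\bfU$ and $\sC^{w_0,w_0}=\Oq(G)$. By \cite{QY}, $\Oq(G)$ is the upper quantum cluster algebra of $\Sg^{\rm BZ}(\bfi)$ over $\K$ in which the frozen variables are not inverted. So the given monomial lies in $\Oq(G)$. By \ref{main} it also lies in $\bfL^{w_0,w_0}$. The elements $q^{-\sfn(b^*)/2}b^*$ form a subset of this basis which spans $\Oq(G)$. Hence the monomial is one of them.
\end{proof}

At $q^{1/2}=1$ the basis $\dB^*$ becomes the dual canonical basis of $\mathbb C[G]$, and the exchange relations become those of \cite{BFZ}. Thus \ref{group} also gives the conjecture of \cite{FZ} on the cluster monomials of $\mathbb C[G]$.

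\end{document}
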